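\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newtheorem{cor}{Corollary}
\newtheorem*{remark}{Remark}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}

\title[Three circle theorem and volume comparison]{Three circle theorem and volume comparison for holomorphic sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We extend Liu's three circle theorem from holomorphic functions to quasi-plurisubharmonic functions. As a consequence, a lower bound on the holomorphic sectional curvature of a complete K\"ahler manifold $M^n$ implies Bishop's inequality for geodesic balls, with rigidity. It also implies the Bishop--Gromov inequality up to a factor $C^n$, and hence Gromov--Hausdorff precompactness. Toric examples show that Bishop--Gromov monotonicity itself is false, and that an exponential factor is necessary.

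When the holomorphic sectional curvature is nonnegative, we sharpen the dimension estimate for holomorphic functions of polynomial growth. We find the optimal bound for manifolds other than $\C^n$, and the optimal bound for manifolds without maximal volume growth. These bounds were known for nonnegative bisectional curvature.
\end{abstract}
\maketitle

\section{\bf{Introduction}}

By a theorem of Hadamard, the logarithm of the maximum modulus of a holomorphic function on $|z|=r$ is convex in $\log r$. G. Liu determined the K\"ahler manifolds on which this remains true. Throughout, $(M^n,\omega)$ is a connected complete K\"ahler manifold, and $H$ is the sectional curvature of its complex lines. For $p\in M$ we write $r=d(p,\cdot)$ and $B_t=B(p,t)$. The space $\OO_d(M)$ consists of the holomorphic functions with $|f|\le C(1+r)^d$.

\begin{theorem}[Liu \cite{L1}]\label{liu}
The function $\log\max_{\overline B_t}|f|$ is convex in $\log t$, for every $p$ and every holomorphic function $f$ on a ball about $p$, if and only if $H\ge0$. In that case a nonzero $f\in\OO_d(M)$ vanishes to order at most $d$ at each point, and $\dim\OO_d(M)\le\dim\OO_d(\C^n)$. Equality for an integer $d\ge1$ forces $M=\C^n$.
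\end{theorem}

Here and below, $M=\C^n$ means a holomorphic isometry. Liu also treats other lower bounds for $H$, as well as sections of nonpositively curved bundles. Yu and Zhang \cite{YZ} extended theorem \ref{liu} to almost Hermitian manifolds. We extend it in a different direction, by allowing the complex Hessian of $\log|f|$ to be negative.

Put $dd^c=\frac{\sqrt{-1}}2\partial\bar\partial$, so that $\omega=dd^c|z|^2$ on $\C^n$. A function $u\not\equiv-\infty$ is \emph{$\lambda\omega$-psh} if it is locally the sum of a smooth and a plurisubharmonic function, and $\lambda\omega+dd^cu\ge0$. For $K\in\R$, let $\sn$ solve $\sn''+K\sn=0$, $\sn(0)=0$, $\sn'(0)=1$, and let $\cs=\sn'$. The simply connected complex space form with $H\equiv4K$ has diameter $D_K$, which is $\pi/(2\sqrt K)$ for $K>0$ and $\infty$ otherwise. For $t<D_K$ define
$$h(t)=\log\frac{\sn^2t}{\cs^2t},\qquad \Phi(t)=2\int_0^t\frac{\sn}{\cs},\qquad V_K(t)=\frac{\pi^n}{n!}\sn^{2n}t.$$
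In the space form, $\Phi(r)$ is a K\"ahler potential and $V_K(t)$ is the volume of a ball of radius $t$. When $K=0$ we have $h=\log t^2$ and $\Phi=t^2$.

\begin{theorem}\label{three}
Suppose $H\ge4K$. Let $\lambda\ge0$ and $R\le D_K$, and let $u$ be $\lambda\omega$-psh on $B_R$. Set $M_u(t)=\max_{\overline B_t}u$. Then $M_u(t)+\lambda\Phi(t)$ is a convex function of $h(t)$ for $0<t<R$.
\end{theorem}

\begin{remark}
The case $\lambda=0$, $u=\log|f|^2$ is Liu's theorem. The case $\lambda>0$ covers sections of positive line bundles. The proof is a short adaptation of Liu's maximum principle. What we gain is that every K\"ahler manifold, even a compact one, carries many $\omega$-psh functions, and their Monge--Amp\`ere measures detect volume.
\end{remark}

Our first application concerns a question left open in the introduction of \cite{L1}: does volume comparison hold when $H\ge0$? The known comparison theorems for balls also assume a bound on the Ricci, bisectional or orthogonal Ricci curvature \cite{Na,LW,NZ}. For compact manifolds with $H\ge4K>0$, Xiong and Yang \cite{XY} proved $\Vol(M)\le V_K(D_K)$ under a hypothesis on the conjugate radius. Datar and Seshadri \cite{DS}, who credit their proof to ChatGPT, recently removed that hypothesis and characterized equality. Their argument uses Riemann--Roch and bounds the total volume. We treat all balls and all signs of the curvature bound.

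\begin{theorem}\label{vol}
Suppose $H\ge4K$. Let $p\in M$ and $0<t<R<D_K$.
\begin{enumerate}
\item $\Vol(B_R)\le V_K(R)$. Equality holds if and only if $B_R$ is holomorphically isometric to a ball of radius $R$ in the space form.
\item $\displaystyle\frac{\Vol(B_R)}{V_K(R)}\le 602^n\,\frac{\Vol(B_t)}{V_K(t)}$.
\end{enumerate}
\end{theorem}

For $K>0$ the diameter of $M$ is at most $D_K$ \cite{T}, so letting $R\to D_K$ in (1) recovers the inequality of \cite{DS}. One would like to replace $602^n$ by $1$. This is impossible, and (2) is optimal apart from the base of the exponential.

\begin{theorem}\label{counter}
There is $\gamma>1$ with the following property. For every sufficiently large $n$ there are a compact toric K\"ahler manifold $M^n$ with $H\ge0$, a point $p$ and radii $t<R$ such that
$$\frac{\Vol(B_R)}{R^{2n}}\ge\gamma^n\,\frac{\Vol(B_t)}{t^{2n}}.$$
\end{theorem}

Gromov's packing argument and the arguments of Milnor \cite{Mi} and Brooks \cite{Br} use nothing beyond the bounds in theorem \ref{vol}. They give the following.

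\begin{cor}
For fixed $n$ and $K$, the pointed complete K\"ahler manifolds $M^n$ with $H\ge4K$ are precompact in the pointed Gromov--Hausdorff topology. If $H\ge0$, every finitely generated subgroup of $\pi_1(M)$ has polynomial growth of degree at most $2n$. If $H\ge-4$, the volume entropy is at most $2n$ and the bottom of the spectrum is at most $n^2$.
\end{cor}

The last bound is sharp. Li and Wang \cite{LW} proved it under a bisectional curvature bound.

\medskip
We now return to the dimension estimate. For nonnegative bisectional curvature it is due to Ni \cite{Ni} and Chen--Fu--Yin--Zhu \cite{CFYZ}. Under the same hypothesis, Chu, Deng, Hao and Li \cite{CDHL} found the second largest possible dimension. They also found the optimal dimension that forces maximal volume growth, refining a result of Liu \cite{L2}. We prove both results assuming only $H\ge0$. Let
$$\nu(M)=\liminf_{t\to\infty}\frac{\Vol(B_t)}{V_0(t)}.$$

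\begin{theorem}\label{dim}
Let $M^n$ be noncompact with $H\ge0$, and let $d\ge1$ be an integer.
\begin{enumerate}
\item If $M\ne\C^n$, then $\dim\OO_d(M)\le\binom{n+d}{n}-\binom{n+d-2}{n-1}$.
\item If $\nu(M)=0$, then $\dim\OO_d(M)\le\binom{n-1+d}{d}$.
\item The limit $e(M)=\lim_{d\to\infty}\dim\OO_d(M)/\dim\OO_d(\C^n)$ exists, and $e(M)\le41^n\nu(M)$. Moreover $e(M)<1$ unless $M=\C^n$.
\end{enumerate}
\end{theorem}

\begin{remark}
The examples in \cite{CDHL} show that (1) and (2) are sharp. The proof of (1) in \cite{CDHL} rests on a splitting theorem of \cite{CFYZ}, which is false for $H\ge0$; see section 6. The inequality $e(M)<1$ is proved in \cite{L1} when $H$ is positive at some point. For a bound of order $d^n$ under nonnegative Ricci curvature, see \cite{W}.
\end{remark}

\begin{remark}
We have not been able to decide whether $e(M)\le\nu(M)$ always holds. Nor do we know the smallest dimension in which Bishop--Gromov monotonicity fails. The constants $602$ and $41$ are not optimized.
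\end{remark}

Theorem \ref{vol} is proved without a Laplacian comparison. We push the function $0$ down on a small ball and take the largest $\omega$-psh function below the result. Its Monge--Amp\`ere measure sweeps the volume of the set where it is negative into the small ball. Theorem \ref{three} shows that this set contains a prescribed large ball. Envelopes of this kind were studied by Ross and Witt Nystr\"om \cite{RW}. Bounding volume by an order of vanishing is also the principle behind \cite{KZ,DS}.

Section 2 contains the proof of theorem \ref{three}. In section 3 we establish two estimates for Monge--Amp\`ere measures which need no curvature hypothesis. Theorems \ref{vol} and \ref{dim} are proved in sections 4 and 5. Section 6 is devoted to examples, including theorem \ref{counter}.

\section{\bf{Three Circle Theorem for quasi-plurisubharmonic functions}}

We take $\omega(X,Y)=\langle JX,Y\rangle$ and $d^cu(X)=-\frac14du(JX)$. Then
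$$dd^cu(X,JX)=\tfrac14\big(\nabla^2u(X,X)+\nabla^2u(JX,JX)\big).$$
Where $r$ is smooth, put $S=\nabla^2r$ and $a=\langle SJ\partial_r,J\partial_r\rangle$. The field $J\partial_r$ is parallel along radial geodesics, so
$$a'+|SJ\partial_r|^2+H(\partial_r)=0.$$
The function $a_K=(\sn\cs)'/(\sn\cs)$ solves $a_K'+a_K^2+4K=0$. Hence $H\ge4K$ gives the Hessian comparison of \cite{LW,L1}:
\begin{equation}\label{hess}
a\le a_K(r).
\end{equation}
Equality at a point forces $H(\partial_r)=4K$ and $SJ\partial_r=a_KJ\partial_r$ along the geodesic from $p$ to that point.

Consider $b=\alpha h-\lambda\Phi+\mathrm{const}$. Since $h''+a_Kh'=0$ and $\Phi''+a_K\Phi'=4$, we have
\begin{equation}\label{radial}
b'=h'(\alpha-\lambda\sn^2),\qquad \big(\lambda\omega+dd^cb(r)\big)(\partial_r,J\partial_r)=\tfrac14b'\,(a-a_K).
\end{equation}

\begin{proof}[Proof of theorem \ref{three}]
It suffices to prove that $M_u+\lambda'\Phi$ is convex in $h$ for each $\lambda'>\lambda$. Fix $0<t_1<t_2<R$. Choose $b=\alpha h-\lambda'\Phi+\mathrm{const}$ with $b(t_i)=M_u(t_i)$. We must show that $M_u\le b$ on $[t_1,t_2]$.

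The function $b$ is strictly concave in $h$, and $b(t_1)\le b(t_2)$. So there is $t_*\in(t_1,t_2]$ such that $b'>0$ on $[t_1,t_*)$ and $b\ge b(t_2)$ on $[t_*,t_2]$. On the second interval $M_u\le M_u(t_2)\le b$. On the first it is enough to prove that $u\le b(r)$ for $t_1\le r\le t_*$.

If this fails, $u-b(r)$ has a positive maximum at a point $q$ with $t_1<t=r(q)<t_*$. We apply Calabi's trick. Let $\gamma$ be a unit speed minimal geodesic from $p$ to $q$, and let $\hat r=\epsilon+d(\gamma(\epsilon),\cdot)$. Then $\hat r$ is smooth near $q$, and $\hat r\ge r$ with equality at $q$. Since $b'(t)>0$, the function $u-b(\hat r)$ has a local maximum at $q$. Therefore $\lambda\omega+dd^cb(\hat r)\ge0$ at $q$. On the other hand, (\ref{hess}) for the center $\gamma(\epsilon)$ gives
$$\big(\lambda\omega+dd^cb(\hat r)\big)(\gamma',J\gamma')\le\lambda-\lambda'+\tfrac14b'(t)\big(a_K(t-\epsilon)-a_K(t)\big).$$
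The right side is negative for small $\epsilon$, which is a contradiction.
\end{proof}

We use the Bedford--Taylor calculus for bounded quasi-plurisubharmonic functions; see \cite{BT,GZ}. Given $0<\delta<R<D_K$, set
$$\chi(t)=\sn^2(R)\big(h(t)-h(R)\big)-\Phi(t)+\Phi(R).$$
By (\ref{radial}), $\chi$ is strictly increasing on $(0,R]$, and $\chi(R)=0$.

\begin{cor}\label{env}
Suppose $H\ge4K$. There is an $\omega$-psh function $\varphi$ on $M$ with $\chi(\delta)\le\varphi\le0$ such that
\begin{itemize}
\item $\varphi\le\chi(\max(r,\delta))<0$ on $B_R$;
\item $(\omega+dd^c\varphi)^n=0$ on $\{\varphi<0\}\setminus\overline B_\delta$.
\end{itemize}
\end{cor}

\begin{proof}
Consider the $\omega$-psh functions on $M$ which are at most $0$ on $M$ and at most $\chi(\delta)$ on $B_\delta$. Let $\varphi$ be the upper semicontinuous regularization of their supremum. Then $\varphi$ belongs to this family, and $\varphi\ge\chi(\delta)$.

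By theorem \ref{three}, $M_\varphi-\chi$ is convex in $h$, and in particular continuous. It is nonpositive at $\delta$ and at $R$, hence in between. This is the first assertion.

The second follows by balayage. On a small coordinate ball in the open set $\{\varphi<0\}\setminus\overline B_\delta$, replace $\varphi$ by the solution of $(\omega+dd^cu)^n=0$ with the same boundary values. If the ball is small enough, the new function is still nonpositive. It then belongs to the family and dominates $\varphi$, so it equals $\varphi$.
\end{proof}

\section{\bf{Estimates for Monge--Amp\`ere measures}}

No curvature bound is assumed in this section. For a bounded $\lambda\omega$-psh function $\varphi$, put
$$\mu_j=(\lambda\omega+dd^c\varphi)^j\wedge\omega^{n-j}.$$
Thus $\mu_0=n!\Vol$. Cutoff functions are obtained by smoothing Lipschitz functions of $r$.

\begin{lemma}\label{parts}
Let $\varphi$ take values in a compact interval $I$. Let $\Psi(s,x)$ be smooth on $I\times M$, compactly supported in the domain of $\varphi$, and monotone in $s$. Suppose $|\nabla_x\Psi|^2\le E\,|\partial_s\Psi|$ for a Borel function $E\ge0$. Then, for $j<n$,
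$$\pm\int\Psi(\varphi,x)\,(\mu_{j+1}-\lambda\mu_j)\le\frac1{16(n-j)}\int E(\varphi,x)\,\mu_j.$$
The sign is $+$ if $\Psi$ is nondecreasing in $s$, and $-$ if it is nonincreasing.
\end{lemma}

\begin{proof}
Let $T=(\lambda\omega+dd^c\varphi)^j\wedge\omega^{n-j-1}$. Integration by parts shows that the left side equals
$$-\int|\partial_s\Psi|\,d\varphi\wedge d^c\varphi\wedge T\mp\int d_x\Psi\wedge d^c\varphi\wedge T.$$
By the Cauchy--Schwarz inequality, this is at most $\int(4|\partial_s\Psi|)^{-1}d_x\Psi\wedge d_x^c\Psi\wedge T$. Here we integrate over $\{\partial_s\Psi\neq0\}$, since $d_x\Psi=0$ elsewhere.

At a given point, write $d_x\Psi\wedge d^c_x\Psi=\frac14|\nabla_x\Psi|^2\beta$. Then $\beta$ and $\omega-\beta$ are semipositive, and $\beta^2=0$. Hence
$$\omega^{n-j}=(n-j)\beta\wedge\omega^{n-j-1}+(\omega-\beta)^{n-j},$$
so that $\beta\wedge T\le\mu_j/(n-j)$. The lemma follows.
\end{proof}

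The next lemma is a Chern--Levine--Nirenberg inequality \cite{CLN} whose constant does not depend on the geometry.

\begin{lemma}\label{cln}
If $\varphi$ is $\lambda\omega$-psh on $B_{t+\ell}$ with oscillation at most $A>0$, then
$$\mu_j(\overline B_t)\le e^{2n}(\lambda+A\ell^{-2})^j\mu_0(B_{t+\ell}).$$
\end{lemma}

\begin{proof}
Assume $0\le\varphi\le A$. Choose a cutoff $0\le\eta\le1$, supported in $B_{t+\ell}$, with $\eta=1$ on $\overline B_t$ and $|\nabla\eta|\le2/\ell$. Put $I_j=\int_{B_{t+\ell}}\eta^{2j}e^{n\varphi/A}\mu_j$. Lemma \ref{parts} applies to $\Psi=\eta^{2j+2}e^{ns/A}$, with $E=16nA\ell^{-2}\eta^{2j}e^{ns/A}$. It gives
$$I_{j+1}\le\frac n{n-j}(\lambda+A\ell^{-2})I_j.$$
Now use $n^n/n!\le e^n$ and $I_0\le e^n\mu_0(B_{t+\ell})$.
\end{proof}

The set $\{\varphi<0\}$ in corollary \ref{env} is not known to be relatively compact, so the usual comparison principle does not apply to it. We use a Gaussian weight instead, in the spirit of \cite{Gr}.

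\begin{lemma}\label{comp}
Let $\varphi$ be $\omega$-psh on $M$ with $-A\le\varphi\le0$, where $A>0$. For $0<\kappa<\frac12$ and $L\ge\max(R,\sqrt A)$,
$$(1-2\kappa)^n\mu_0\big(\{\varphi<0\}\cap B_R\big)\le\mu_n(\{\varphi<0\})+\frac{C(n)}\kappa\, e^{-\kappa L^2/(2A)}\mu_0(B_{5L}).$$
\end{lemma}

\begin{proof}
Choose a smooth $\rho\ge0$ with $\rho=0$ on $B_R$, $\rho\ge L$ outside $B_{3L}$, and $|\nabla\rho|\le2$. Choose a cutoff $0\le\eta\le1$, supported in $B_{4L}$, with $\eta=1$ on $B_{3L}$ and $|\nabla\eta|\le2/L$. For $v=-s\in[0,A]$ and $k>0$, put
$$F=1-e^{-kv},\qquad W=\exp\Big(-\frac{\kappa\rho^2}{A+v}\Big),\qquad\Psi=FW\eta^2.$$
Then $\partial_v\Psi\ge F\eta^2\partial_vW\ge0$ and $|\nabla_xW|^2\le16\kappa W\partial_vW$. Where $\nabla\eta\neq0$ we have $\rho\ge L$, and therefore
$$\frac{W^2}{\partial_vW}\le\frac{4A^2}{\kappa L^2}e^{-\kappa L^2/(2A)}.$$
We also have
$$|\nabla_x\Psi|^2\le2F^2\eta^4|\nabla_xW|^2+8F^2W^2\eta^2|\nabla\eta|^2.$$
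So lemma \ref{parts} applies with
$$E=32\kappa\Psi+128\kappa^{-1}e^{-\kappa L^2/(2A)}\mathbf 1_{B_{4L}}.$$
For $J_j=\int\Psi(\varphi,x)\mu_j$ it gives
$$(1-2\kappa)J_j\le J_{j+1}+8\kappa^{-1}e^{-\kappa L^2/(2A)}\mu_j(B_{4L}).$$
By lemma \ref{cln}, $\mu_j(B_{4L})\le(2e^2)^n\mu_0(B_{5L})$. Also $J_n\le\mu_n(\{\varphi<0\})$. Iterate over $j$ and let $k\to\infty$.
\end{proof}

\section{\bf{Volume comparison}}

Applying lemma \ref{comp} to the function of corollary \ref{env}, we obtain
\begin{equation}\label{pre}
(1-2\kappa)^n\mu_0(B_R)\le\mu_n(\overline B_\delta)+\frac{C(n)}\kappa\,e^{-\kappa L^2/(2A)}\mu_0(B_{5L})
\end{equation}
whenever $A\ge|\chi(\delta)|$ and $L\ge\max(R,\sqrt A)$. Our first task is to remove the last term.

\begin{prop}\label{growth}
If $H$ is bounded below, then $\Vol(B_t)$ grows at most exponentially in $t$.
\end{prop}

\begin{proof}
After scaling, $H\ge-4$. Fix any center $q$ and any $t\le1$. We use (\ref{pre}) with $K=-1$, $R=4t$, $\delta=t/2$ and $\kappa=\frac14$. We may take $A=C_0t^2$, with $C_0$ an absolute constant. Bound $\mu_n(\overline B_\delta)$ by lemma \ref{cln}, and let $L=Nt$ for an integer $N\ge\max(4,\sqrt{C_0})$. This gives
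\begin{equation}\label{almost}
\Vol B(q,4t)\le C_1\Vol B(q,t)+C_1e^{-N^2/(8C_0)}\Vol B(q,5Nt),
\end{equation}
where $C_1=C_1(n)$. We may assume $C_1\ge4^{2n}$. Set $D=2C_1$, and fix $N$ so large that $D^{10N}e^{-N^2/(8C_0)}\le1$. Call a pair $(q,t)$ \emph{good} if $\Vol B(q,4t)\le D\Vol B(q,t)$.

Let $s\ge t$, and suppose that $(q',t/2)$ is good for all $q'\in B(q,s)$. Take a maximal $t$-separated set $\{q_i\}$ in $B(q,s-t/2)$. The balls $B(q_i,t/2)$ are disjoint and lie in $B(q,s)$. The balls $B(q_i,2t)$ cover $B(q,s+t/2)$. Therefore
\begin{equation}\label{step}
\Vol B(q,s+t/2)\le D\Vol B(q,s).
\end{equation}
Consequently, if $(q',t/2)$ is good for all $q'\in B(q,5Nt)$, then
$$\Vol B(q,5Nt)\le D^{10N}\Vol B(q,t),$$
and $(q,t)$ is good by (\ref{almost}).

A pair $(q,t)$ with $t\le1$ which is not good would thus produce a sequence of such pairs $(q_k,2^{-k}t)$, with $q_k\in B(q,10Nt)$. This is impossible, because as $s\to0$ the ratio $\Vol B(q',4s)/\Vol B(q',s)$ tends to $4^{2n}<D$, uniformly for $q'$ in a compact set. So all pairs with $t\le1$ are good. Now (\ref{step}) with $t=1$ proves the proposition.
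\end{proof}

Let $L\to\infty$ and then $\kappa\to0$ in (\ref{pre}). For the function $\varphi$ of corollary \ref{env} we find
\begin{equation}\label{key}
\int_{B_R}\omega^n\le\int_{\overline B_\delta}(\omega+dd^c\varphi)^n.
\end{equation}

\begin{proof}[Proof of theorem \ref{vol} (2)]
Let $\ell=\frac12\min(t,|K|^{-1/2})$ and $\delta=t-\ell$. For $s\in[\delta,t]$ we claim that
$$\chi'(s)=\frac{2(\sn^2R-\sn^2s)}{\sn s\,\cs s}\le4\ell\,\frac{\sn^2R}{\sn^2s}\le4e^3\ell\,\frac{\sn^2R}{\sn^2t}.$$
For $K\le0$, the first inequality follows from $\sn s/\cs s\le2\ell$. For $K>0$, it follows from $\sn^2R-\sn^2s\le\sn^2R\,\cs^2s$ and $\sn s\le2\ell$. The second inequality holds because $(\log\sn)'\le1/s+|K|^{1/2}\le3/(2\ell)$ on $[\delta,t]$.

The oscillation of $\varphi$ on $B_t$ is at most $\chi(t)-\chi(\delta)$. By (\ref{key}) and lemma \ref{cln},
$$\Vol(B_R)\le e^{2n}\Big(1+4e^3\frac{\sn^2R}{\sn^2t}\Big)^n\Vol(B_t).$$
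Since $e^2(1+4e^3)<602$, the proof is complete.
\end{proof}

For the sharp inequality we estimate the right side of (\ref{key}) more carefully. Let $\tilde B_t$ be the ball of radius $t$ in $T_pM$. On a ball where $\exp_p$ is a local diffeomorphism, we pull back the K\"ahler structure and write $r=|v|$.

\begin{definition}
A radius $\delta<D_K$ is \emph{regular} if, on the closure of $\tilde B_\delta$, the map $\exp_p$ is a local diffeomorphism and $dd^c\Phi(r)>0$.
\end{definition}

The regular radii form an open interval with left endpoint $0$.

\begin{lemma}\label{mass}
Suppose $H\ge4K$. Let $\delta$ be regular, $\lambda\ge0$, $\alpha>\lambda\sn^2\delta$, and $b=\alpha h-\lambda\Phi+\mathrm{const}$. There is a number $Q\le(\pi\alpha)^n$ such that
$$\int_{\overline B_\delta}(\lambda\omega+dd^cu)^n\le Q$$
for every $\lambda\omega$-psh function $u$ satisfying $b(\delta)\le u\le b(\max(r,\delta))$ near $\overline B_\delta$. One can take $Q<(\pi\alpha)^n$ unless $\tilde B_\delta$ is holomorphically isometric to the ball of radius $\delta$ in the space form.
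\end{lemma}

\begin{proof}
Put $\sigma(t)=b'(t)/\Phi'(t)=\alpha/\sn^2t-\lambda$. This function is decreasing, and it is positive on $(0,\delta]$. Define
$$Q(t)=\int_{\tilde B_t}\big(\lambda\omega+\sigma(t)\,dd^c\Phi\big)^n.$$

Let $\delta'>\delta$ be close to $\delta$, and let $\sigma'>\sigma(\delta)$. Since $b$ is concave in $\Phi$, the function $\tilde u=u\circ\exp_p$ satisfies
$$b(\delta)\le\tilde u\le b(\delta)+\sigma(\delta)\big(\Phi-\Phi(\delta)\big)_+\quad\text{on }\tilde B_{\delta'}.$$
Put $\psi=b(\delta)+\sigma'(\Phi-\Phi(\delta))$. For small $\epsilon>0$, the $\lambda\omega$-psh function $\max(\tilde u+\epsilon,\psi)$ equals $\tilde u+\epsilon$ near the closure of $\tilde B_\delta$, and equals $\psi$ near $\partial\tilde B_{\delta'}$. The map $\exp_p$ sends the closure of $\tilde B_\delta$ onto $\overline B_\delta$. So Stokes' theorem gives
$$\int_{\overline B_\delta}(\lambda\omega+dd^cu)^n\le\int_{\tilde B_{\delta'}}(\lambda\omega+dd^c\psi)^n.$$
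As $\delta'\to\delta$ and $\sigma'\to\sigma(\delta)$, the right side tends to $Q(\delta)$. We take $Q=Q(\delta)$.

Since $dd^c\Phi=\omega$ at $p$, we have $Q(t)\to(\pi\alpha)^n$ as $t\to0$. Let $\beta=\lambda\omega+dd^cb(r)$. On $\partial\tilde B_t$ we have $d^cb=\sigma(t)d^c\Phi$, and $\omega$ is exact on $\tilde B_\delta$. Hence
$$Q(\delta)-Q(t)=\int_{\tilde B_\delta\setminus\tilde B_t}\beta^n.$$
On the complex hyperplane orthogonal to $\partial_r$, the form $\beta$ equals $\lambda\omega+\sigma\,dd^c\Phi$ and is positive definite. By (\ref{hess}) and (\ref{radial}), $\beta(\partial_r,J\partial_r)\le0$. Thus $\beta^n\le0$, with strict inequality wherever $a<a_K$. This proves $Q(\delta)\le(\pi\alpha)^n$.

Suppose that equality holds. Then $a\equiv a_K$, so $H(\partial_r)=4K$ and $SJ\partial_r=a_KJ\partial_r$ on $\tilde B_\delta$. Let $\theta=\iota_{\partial_r}\omega$. Every radial Jacobi field $Y$ vanishing at the origin satisfies $\theta(Y)'=a_K\theta(Y)$. In polar coordinates this means $\theta=\sn(r)\cs(r)\theta_0$, where $\theta_0$ is the standard contact form of the unit sphere. The closed form $\omega-\frac12d(\sn^2(r)\theta_0)$ is annihilated by $\partial_r$, so it is independent of $r$. It tends to $0$ as $r\to0$, so it vanishes. Thus $\omega$, and with it the volume density, has the same expression in polar coordinates as in the space form.

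Let $S^\perp$ be the restriction of $S$ to the orthogonal complement of $\partial_r$ and $J\partial_r$. We have shown that $\operatorname{tr}S^\perp=(2n-2)\cs/\sn$. Let $X$ be a unit vector in this complement. The direction $\partial_r$ minimizes $H$. Average $H(\partial_r+s(\cos\vartheta\,X+\sin\vartheta\,JX))$ over $\vartheta$ and take the coefficient of $s^2$. This gives
$$\sec(\partial_r,X)+\sec(\partial_r,JX)\ge2K.$$
The traced Riccati equation for $S^\perp$ now yields $|S^\perp|^2\le(2n-2)(\cs/\sn)^2$. Hence $S^\perp=(\cs/\sn)\,\mathrm{Id}$. So the metric also has the same expression as in the space form. The metric and $\omega$ together determine $J$.
\end{proof}

\begin{proof}[Proof of theorem \ref{vol} (1)]
Let $\delta<R$ be regular. Apply lemma \ref{mass} to $\varphi$, with $\lambda=1$, $\alpha=\sn^2R$ and $b=\chi$. Together with (\ref{key}), it gives $n!\Vol(B_R)\le\pi^n\sn^{2n}R$.

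Suppose that equality holds. Then $\tilde B_\delta$ is the model ball for every regular $\delta<R$. Let $\delta_0$ be the supremum of these radii. If $\delta_0<R$, then by continuity $\exp_p$ is nondegenerate and $dd^c\Phi=\omega$ on the closure of $\tilde B_{\delta_0}$. So $\delta_0$ is regular, which contradicts the openness of this condition. Hence $\tilde B_R$ is the model ball. The local isometry $\exp_p:\tilde B_R\to B_R$ is onto and the two volumes agree, so it is injective. The converse is clear.
\end{proof}

\section{\bf{Dimension estimates}}

In this section $M$ is noncompact, $H\ge0$ and $K=0$. Let $1,f_1,\dots,f_N$ be a basis of $\OO_d(M)$. Write $F_d=(f_1,\dots,f_N)$, and let $Y_d\subset\C^N$ be the Zariski closure of $F_d(M)$.

Suppose that the generic rank of $F_d$ is $m<n$. Near a generic point there are coordinates in which every $f\in\OO_d(M)$ depends on only $m$ variables. By theorem \ref{liu}, $f$ is determined by its $d$-jet there. Hence
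\begin{equation}\label{lowrank}
\dim\OO_d(M)\le\binom{n-1+d}d.
\end{equation}
If the generic rank is $n$, then $\dim Y_d=n$. Indeed, polynomials of degree $k$ in $F_d$ lie in $\OO_{kd}(M)$, whose dimension is $O(k^n)$.

\begin{prop}\label{degree}
If $F_d$ has generic rank $n$, then $\deg Y_d\le41^n\nu(M)d^n$. If in addition $M$ is not flat, then $\deg Y_d\le\theta d^n$ for a constant $\theta<1$ independent of $d$.
\end{prop}

\begin{proof}
Fix $p$ and $\delta>0$. The compact set $E=F_d(\overline B_\delta)$ is not pluripolar in $Y_d$. We use the following standard fact; see \cite[Section 1]{BB}, applied to the hyperplane bundle on a resolution of the projective closure of $Y_d$. The extremal function of $E$ is a plurisubharmonic function $V$ on the regular part of $Y_d$ with these properties:
\begin{itemize}
\item $0\le V\le\log(1+|z|^2)+C$, and $V=0$ on $E$ outside a pluripolar set;
\item $(dd^cV)^n$ is carried by $E$, charges no pluripolar set, and has total mass $\pi^n\deg Y_d$.
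\end{itemize}

The function $u=\frac1dV\circ F_d$ is locally bounded, so it extends plurisubharmonically across the preimage of the singular locus. It vanishes on $B_\delta$, and $0\le u\le\log(1+r^2)+C$. Theorem \ref{three} gives $u\le\log^+(r^2/\delta^2)$. Outside a pluripolar set, each point of $E$ is the image of a point of $\overline B_\delta$ at which $F_d$ is a local biholomorphism to $Y_d$. Therefore
$$\pi^n\deg Y_d\le d^n\int_{\overline B_\delta}(dd^cu)^n.$$

By lemma \ref{cln}, with $\lambda=0$, $\ell=\delta$ and $A=\log4$, the integral is at most
$$\pi^n(4e^2\log4)^n\,\frac{\Vol(B_{2\delta})}{V_0(2\delta)}.$$
Since $4e^2\log 4<41$, the first assertion follows on taking the lower limit as $\delta\to\infty$.

For the second assertion, choose $p$ where the curvature is nonzero, and choose $\delta$ regular. Then apply lemma \ref{mass} with $\lambda=0$ and $\alpha=1$.
\end{proof}

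\begin{proof}[Proof of theorem \ref{dim} (2) and (3)]
If $\nu(M)=0$, proposition \ref{degree} shows that no $F_d$ has rank $n$. So (2) follows from (\ref{lowrank}).

If no $F_d$ has rank $n$, then $e(M)=0$ by (\ref{lowrank}), and (3) holds. Otherwise, choose local coordinates centered at some point and consisting of functions in some $\OO_{d_0}(M)$. Let $v(f)\in\mathbb N^n$ be the least exponent in the Taylor series of $f$, in the graded lexicographic order. Put
$$\Gamma_d=\{v(f):0\ne f\in\OO_d(M)\}.$$
Then $\#\Gamma_d=\dim\OO_d(M)$. The semigroup $\bigcup_d\Gamma_d\times\{d\}$ generates $\mathbb Z^{n+1}$, and $|\alpha|\le d$ for $\alpha\in\Gamma_d$ by theorem \ref{liu}.

For such a semigroup, \cite[Propositions 2.1 and 3.1]{LM} state that $c=\lim\#\Gamma_d/d^n$ exists, and that for each $\epsilon>0$ and all large $d$,
$$\lim_{k\to\infty}\frac{\#(k\Gamma_d)}{(kd)^n}\ge c-\epsilon.$$
Here $k\Gamma_d$ is the $k$-fold sumset. Its cardinality is at most the dimension of the space of polynomials of degree at most $k$ on $Y_d$. That dimension is $\deg Y_d\,k^n/n!+O(k^{n-1})$. Hence
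$$e(M)=n!\,c\le\liminf_{d\to\infty}\frac{\deg Y_d}{d^n}.$$
Now (3) follows from proposition \ref{degree}, since a complete flat manifold other than $\C^n$ has $\nu(M)=0$.
\end{proof}

\begin{proof}[Proof of theorem \ref{dim} (1)]
The stated bound equals $\binom{n+d-1}n+\binom{n+d-2}d$. Suppose that it is exceeded, and fix any $p\in M$. The functions in $\OO_d(M)$ vanishing to order at least $d$ at $p$ form a space of dimension greater than $\binom{n+d-2}d$. By theorem \ref{liu}, their terms of degree $d$ form a space $W$ of homogeneous polynomials on $T_pM\cong\C^n$ of the same dimension.

The polynomial map defined by $W$ has generic rank $n$. This is clear for $n=1$. For $n\ge2$, suppose it fails. Then near a generic point of $\PP^{n-1}$ the ratios of elements of $W$ depend on at most $n-2$ local coordinates. A nonzero form of degree $d$ vanishes to order at most $d$, so we would get $\dim W\le\binom{n-2+d}d$.

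We may therefore choose $F=(f_1,\dots,f_n)$, with $f_i\in\OO_d(M)$, such that
$$F(\exp_ptv)=t^d\big(P(v)+O(t)\big),$$
where $P:\C^n\to\C^n$ is homogeneous of degree $d$ and dominant. In particular $F_d$ has generic rank $n$, so $\nu(M)>0$. It remains to prove that $H$ vanishes identically at $p$. For then $M$ is flat, and so $M=\C^n$.

\begin{claim}\label{contact}
Let $U\not\equiv-\infty$ be plurisubharmonic on $\C^n$. Suppose that $e^U$ is continuous and $U(\zeta y)=U(y)+\log|\zeta|^2$ for $\zeta\in\C$. Then $\max_{|v|=1}U(P(v))$ is attained at some $v$ with $H(v)=0$.
\end{claim}

Let $u=\frac1dU\circ F$. The function $M_u(t)-\log t^2$ is convex in $\log t$. It is bounded above as $t\to\infty$, and it tends to $m=\frac1d\max_{|v|=1}U(P(v))$ as $t\to0$. So it is identically $m$.

Hence, for each small $t$, the function $u-\log r^2$ attains its maximum $m$ at a point $\exp_p(tv_t)$ with $|v_t|=1$. At that point $dd^c\log r^2\ge0$. By (\ref{radial}), equality holds there in (\ref{hess}), and so $H(v_t)=0$. Any limit point of $v_t$ as $t\to0$ has the required properties. This proves the claim.

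\medskip
For $n=1$ we are done. Let $n\ge2$, and suppose that $H\not\equiv0$ at $p$. Then $Z=\{[v]:H(v)=0\}$ has measure zero in $\PP^{n-1}$. Choose a nonzero homogeneous polynomial $g$ of degree $k\ge1$ that vanishes on the critical values of $P$. On $\Omega=\{[v]:g(P(v))\ne0\}$, the map $P$ induces a local biholomorphism to $\PP^{n-1}$. Fix a smooth embedding $\xi:\PP^{n-1}\to\R^N$. For $w\in\R^N$ put
$$U_w(y)=\tfrac12\log|y|^2+\tfrac1{2k}\log|g(y)|^2+\langle w,\xi([y])\rangle.$$
For small $w$, the function $U_w$ satisfies the hypotheses of claim \ref{contact}.

The function $G_w=U_w(P(v))-d\log|v|^2$ on $\PP^{n-1}$ is smooth on $\Omega$ and equals $-\infty$ elsewhere. Consider the pairs $([v],w)\in\Omega\times\R^N$ with $dG_w([v])=0$. Since $\xi\circ P$ is an immersion on $\Omega$, these pairs form an affine bundle over $\Omega$ whose total space has dimension $N$. The part lying over $Z$ has measure zero, and hence so does its projection to $\R^N$. So for almost every $w$, no maximum point of $G_w$ lies in $Z$. This contradicts claim \ref{contact}.
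\end{proof}

\section{\bf{Examples}}

Zhang \cite{SZ} proved that Guillemin's metric on a compact toric manifold has $H>0$. We need a larger supply of toric metrics with $H\ge0$.

\begin{definition}
A smooth convex function $G$ on an open subset of $\R^n$ is \emph{admissible} if, for all $v\in\C^n$ and $y\in\R^n$,
$$G^{(4)}(v,v,\bar v,\bar v)+4G^{(3)}(v,\bar v,y)+2G''(y,y)\ge0.$$
\end{definition}

Admissibility is preserved by positive linear combinations and by composition with affine maps. If $G''>0$, minimizing over $y$ turns the condition into
$$\mathcal H_G(v):=G^{(4)}(v,v,\bar v,\bar v)-2|G^{(3)}(v,\bar v,\cdot)|^2\ge0,$$
where the norm is taken with respect to $G''$. In one variable,
$$\mathcal H_G(v)=-|v|^4(G'')^2(1/G'')''.$$
In particular $t\log t$ is admissible.

\begin{lemma}\label{toric}
Let $P=\bigcap\{\ell_i\ge0\}$ be a Delzant polytope, and let $G_P=\frac12\sum\ell_i\log\ell_i$. Let $G_1$ be admissible near $P$, and put $G=G_P+G_1$. Then
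$$\sum G_{ij}dx_idx_j+\sum G^{ij}d\theta_id\theta_j$$
extends to a K\"ahler metric with $H\ge0$ on the toric manifold of $P$.
\end{lemma}

\begin{proof}
The function $\det G''/\det G_P''=\det(I+(G_P'')^{-1}G_1'')$ is smooth and positive on $P$. So the metric extends smoothly, by the criterion of Guillemin and Abreu \cite{Gu,Ab}.

Let $\phi$ be the Legendre transform of $G$. In the holomorphic coordinates $\nabla G+\sqrt{-1}\theta$, the metric has matrix $\phi''$. For $a\in\C^n$, the curvature $R(a,\bar a,a,\bar a)$ is therefore a positive multiple of
$$-\phi^{(4)}(a,a,\bar a,\bar a)+|\phi^{(3)}(a,a,\cdot)|^2.$$
Put $v=\phi''a$. Differentiating $\phi''=(G'')^{-1}$ gives $|\phi^{(3)}(a,a,\cdot)|=|G^{(3)}(v,v,\cdot)|$ and
$$\phi^{(4)}(a,a,\bar a,\bar a)=-G^{(4)}(v,v,\bar v,\bar v)+|G^{(3)}(v,v,\cdot)|^2+2|G^{(3)}(v,\bar v,\cdot)|^2.$$
So the curvature is a positive multiple of $\mathcal H_G(v)$. This is nonnegative, because $G$ is a sum of admissible functions.
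\end{proof}

Theorem \ref{counter} comes from a planar example in which a concave function grows faster than the square of the distance.

\begin{prop}\label{plane}
There exist a compact convex polygon $\Delta\subset\R^2$, an admissible $G$ near $\Delta$ with $G''>0$, a concave piecewise affine function $\psi\ge0$ on $\Delta$, an interior point $z_0$, and numbers $0<t<R$ and $b>(R/t)^2$ with the following properties. Let $\rho$ be the intrinsic distance from $z_0$ in $(\Delta,G'')$. Then
\begin{itemize}
\item $\psi<1$ on $\{\rho<t\}$;
\item $\psi>b$ and $\rho<R$ on some closed disc $E$ in the interior of $\Delta$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: the metric.} On the quadrant $x,y>0$, introduce the coordinates $u=x^{3/4}$ and $w=y^{2/3}$. Let $G_0(x,y)$ have Hessian
$$\tfrac9{16}x^{-1/2}dx^2+\tfrac49y^{-2/3}dy^2=du^2+dw^2.$$
Since $x^{1/2}$ and $y^{2/3}$ have negative second derivatives, $\mathcal H_{G_0}(v)>0$ for $v\ne0$.

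From now on, points are written in the coordinates $(u,w)$. Let $\Sigma=[\frac12,2]^2$, and let $\sigma$ be the segment from $(2,1)$ to $(1,1)$. Choose a smooth function $f$ supported in $\Sigma$, with $f_{xx}\le0$ and $f_{xx}\not\equiv0$ on $\sigma$. Fix $\tau>0$ so small that $G=G_0+\tau f$ is admissible and $G''>0$. In the metric $G''$, the segment $\sigma$ has length $1-\eta$ for some $\eta>0$.

Fix $\vartheta\in(0,\frac\pi2)$ so small that $\cos\vartheta-2\sin\vartheta>1-\eta/2$. For large $L$, let
$$z_0=(2,1)+L(\cos\vartheta,\sin\vartheta).$$
Let $\Gamma_L$ be the segment from $z_0$ to $(2,1)$, followed by $\sigma$. Its length is $L+1-\eta$.

On the other hand, every path from $z_0$ to $(1,3)$ has length greater than $L+1-\eta/2$. To see this, use the function $u\cos\vartheta+w\sin\vartheta$, which has unit gradient outside $\Sigma$. A path avoiding $\Sigma$ has length at least $L+\cos\vartheta-2\sin\vartheta$. A path meeting $\Sigma$ needs length at least $L-\sin\vartheta$ to reach $\Sigma$, and length at least $1$ after it last leaves $\Sigma$.

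\emph{Step 2: the polygon.} Let $y_1=3^{3/2}$ and
$$U=\{1\le y\le y_1,\ 1\le x\le1+\kappa y\}.$$
Fix $\kappa>0$ so small that the side $y=y_1$ of $U$ has length less than $\eta/2$. This side contains $(1,3)$. So every path from $z_0$ to this side is longer than $\Gamma_L$.

As $L\to\infty$, we have $x(z_0)\asymp L^{4/3}$ and $y(z_0)\asymp L^{3/2}$. Hence there is $D>0$, independent of $L$, such that
$$\psi_1=1+\frac{1+\kappa y-x}D$$
is positive on every $\Gamma_L$. Put $y_0=y(z_0)>y_1$, and define
$$\psi_2=\frac{2y_0-y}{2y_0-y_1},\qquad\psi=\min(\psi_1,\psi_2),\qquad\Delta=\{x\ge1,\ y\ge1,\ \psi\ge0\}.$$
In the coordinates $(x,y)$, the set $\Delta$ is a compact convex polygon. It contains $\Gamma_L$, it has $z_0$ in its interior, and $\Delta\cap\{\psi\ge1\}=U$.

\emph{Step 3: the radii.} Let $t=\min_U\rho$, attained at $z_*$. Then $\psi<1$ on $\{\rho<t\}$, and $\psi(z_*)=1$. Since $\Gamma_L$ ends in $U$, step 2 shows that $y(z_*)<y_1$. Hence $\psi_2(z_*)>1=\psi_1(z_*)$, and in particular $x(z_*)>1$.

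Decrease the $x$-coordinate of $z_*$ by a small $\epsilon>0$. We reach a point of $U$ at which
$$\psi=1+\epsilon/D,\qquad\rho\le t+C\epsilon,$$
where $C$ is independent of $L$. Since $t\to\infty$ as $L\to\infty$, we may fix $L$ so that $t>2CD$. Then $1+\epsilon/D>(1+C\epsilon/t)^2$ for small $\epsilon$. Take $R$ slightly larger than $t+C\epsilon$, and $b$ slightly smaller than $1+\epsilon/D$. The disc $E$ exists by continuity.
\end{proof}

\begin{proof}[Proof of theorem \ref{counter}]
With the data of proposition \ref{plane}, and for $n\ge3$, define
$$\hat\Delta=\{(z,s)\in\Delta\times\R^{n-2}:|s_i|\le\psi(z)/2\},\qquad\hat E=E\times[-b/2,b/2]^{n-2}.$$
Then $\hat\Delta$ is a convex polytope, and $\hat E$ is a compact subset of its interior. Regard $G$ as a function on $\hat\Delta$ that does not depend on $s$.

Each point of $\hat E$ is joined to $(z_0,0)$ by a path in the interior of $\hat\Delta$ whose $G''$-length is less than $R$. By compactness, we can choose all these paths inside one compact subset of the interior, with bounded Euclidean length, and with $G''$-length at most some $R'<R$.

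Choose a Delzant polytope $P\subset\hat\Delta$ containing this compact set in its interior. This is possible because Delzant polytopes are dense among convex bodies. Indeed, if $P_1$ is rational and $P_2$ is a Delzant polytope whose normal fan refines that of $P_1$, then $P_1+\epsilon P_2$ is Delzant.

Let $M$ be the toric manifold of $P$. Give it $N^{-1}$ times the metric of lemma \ref{toric} with $G_1=NG$. Then $H\ge0$. Let $p$ lie over $(z_0,0)$. The moment map pushes the volume forward to $c$ times Lebesgue measure on $P$, for some $c>0$.

The metric on the base is $G''+G_P''/N$, so the projection $M\to(\Delta,G'')$ does not increase distances. Since $\psi<1$ on $\{\rho<t\}$, we get
$$\Vol(B_t)\le c\,|\Delta|.$$
As $N\to\infty$, the lengths of the chosen paths converge uniformly to their $G''$-lengths. The torus fibers over $\hat E$ have diameter $O(N^{-1/2})$. So for large $N$ the preimage of $\hat E$ lies in $B_R$, and
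$$\Vol(B_R)\ge c\,|E|\,b^{n-2}.$$
Therefore
$$\frac{\Vol(B_R)/R^{2n}}{\Vol(B_t)/t^{2n}}\ge\frac{|E|}{b^2|\Delta|}\Big(\frac{bt^2}{R^2}\Big)^n.$$
The planar data do not depend on $n$, so any $\gamma$ with $1<\gamma<bt^2/R^2$ will do.
\end{proof}

We end with the example mentioned after theorem \ref{dim}. Suppose that $M$ is simply connected with nonnegative bisectional curvature, and that some $f\in\OO_d(M)$ vanishes to order exactly $d\ge1$ at a point. Then $M$ splits off a factor $\C$, by \cite{CFYZ}. This fails for $H\ge0$.

For $k\ge1$, let $S^1$ act on $\C^3$ with weights $(1,1,-k)$, and put
$$M=\{|z_1|^2+|z_2|^2-k|z_3|^2=1\}/S^1.$$
This is the total space of $\OO_{\PP^1}(-k)$. The quotient metric is complete. It has $H\ge0$, as does every K\"ahler reduction of flat space \cite[Section 3]{SZ}.

The function $z_1^kz_3$ lies in $\OO_{k+1}(M)$ and vanishes to order $k+1$ at $[0,1,0]$. Yet $M$ has no factor $\C$, because it contains a compact curve of negative self-intersection. By proposition \ref{degree}, $M$ has maximal volume growth. For $k\ge3$ its first Chern class is negative on that curve, so $M$ carries no K\"ahler metric with nonnegative Ricci curvature.

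\end{document}
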